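\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{claim}[teo]{Claim}
\newtheorem{rmk}[teo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{\bf\Large Global regularity for the planar Navier--Stokes--Fourier system with temperature dependent viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract.} We prove that the incompressible Navier--Stokes--Fourier system with viscous heating has a unique global strong solution for data of any size, in every smooth bounded planar domain with no-slip, insulated walls. The viscosity and the conductivity depend on the temperature and stay between positive constants. The only further condition is that the viscosity vary slowly at infinity, which holds for all monotone laws, in particular for every Arrhenius law. For the Stokes--Fourier system the result holds in all dimensions. As an application we show that, for arbitrary positive material laws, a planar flow stays regular as long as its temperature is bounded.

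\medskip

\noindent{\bf Résumé.} On démontre l'existence globale et l'unicité des solutions fortes du système de Navier--Stokes--Fourier incompressible avec échauffement visqueux dans un domaine plan, pour des données de taille quelconque. La viscosité et la conductivité dépendent de la température et sont comprises entre deux constantes positives, la viscosité étant à variation lente à l'infini. Pour le système de Stokes--Fourier, le résultat vaut en toute dimension.

\medskip

\noindent{\bf Keywords.} Global regularity, Heat conducting fluids, Quadratic gradient growth, Morrey estimates.

\medskip

\noindent{\bf MSC2020.} 35Q35, 35B65, 76D03, 35K59.\par}

\section{Introduction}

In 1959 Ladyzhenskaya \cite{La} proved that an incompressible flow of constant viscosity in a planar domain never loses its regularity. In a real liquid the viscosity changes with the temperature, and the temperature is raised by friction. The two effects lead to the Navier--Stokes--Fourier system
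\begin{equation}\label{NSF}
\left\{
\begin{array}{rcll}
u_t+\chi\dv(u\otimes u)-\dv(2\nu(\theta)Du)+\nabla\pi&=&f&\text{in }\Omega\\
\dv u&=&0&\text{in }\Omega\\
\theta_t+\chi\,u\cdot\nabla\theta-\dv(\kappa(\theta)\nabla\theta)&=&2\nu(\theta)|Du|^2&\text{in }\Omega\\
u=0,\quad\partial_{\mathbf n}\theta&=&0&\text{on }\partial\Omega,
\end{array}\right.
\end{equation}
where $Du$ is the symmetric part of $\nabla u$ and $\chi=1$. The choice $\chi=0$ gives the Stokes--Fourier system. To our knowledge, it has remained open whether Ladyzhenskaya's theorem extends to \eqref{NSF}, unless the rate of change of $\nu$ is quantitatively restricted. We give a positive answer without such a restriction.

The obstacle is the heat source, which is quadratic in the gradient and a priori only integrable. Such a source gives no continuity of $\theta$. The velocity then solves a system with measurable coefficients, to which the De Giorgi--Nash theorem does not apply. The difficulty is already present for $\chi=0$ and $f=0$. In that case the equations are invariant under $(x,t)\mapsto(rx,r^2t)$, and the energy estimate is supercritical in every dimension.

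Weak solutions of heat conducting incompressible models were studied by Lions \cite{Li}, Feireisl and Málek \cite{FM}, and Bulíček, Feireisl and Málek \cite{BFM}. Planar solutions that satisfy the entropy equality are constructed in \cite{ABK}. The regularity results closest to ours concern periodic flows. Bulíček, Kaplický and Málek \cite{BKM} obtained maximal $L^2$ regularity for the Stokes--Fourier system. Bulíček, Málek and Shilkin \cite{BMS} obtained classical planar solutions for a class of generalized Newtonian fluids. Both papers impose structural conditions on the dependence of the stress on the temperature.

More is known when a scalar equation provides continuity from the start. This is the case for the planar Boussinesq system without viscous heating \cite{WZ}, \cite{SZ}, for flows with a single velocity component \cite{Sh}, and for the thermistor problem \cite{YL}. From the last we borrow the idea of deducing continuity of the temperature from a Morrey bound on the heat source.

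\medskip

Our setting is the following. The domain $\Omega\subset\R^n$, $n\ge2$, is smooth and bounded, $\Omega_T=\Omega\times(0,T)$, and $f\in L^\infty(\Omega_T)$ for every $T<\infty$. We fix $s>n+2$ and take initial data
\begin{equation}\label{data}
u_0,\theta_0\in W^{2-2/s,s}(\Omega),\quad \dv u_0=0,\quad \min_{\overline\Omega}\theta_0>0,\quad u_0=0,\ \partial_{\mathbf n}\theta_0=0\ \text{ on }\partial\Omega .
\end{equation}
A \emph{strong solution} on $[0,T_*)$ is a solution with $u,\theta\in W^{2,1}_s(\Omega_T)$ and $\nabla\pi\in L^s(\Omega_T)$ for all $T<T_*$. In particular $u$, $\theta$, $\nabla u$ and $\nabla\theta$ are Hölder continuous up to the boundary. The functions $\nu,\kappa\in C^2((0,\infty))$ are positive, and at high temperatures we ask that
\begin{equation}\label{H}\tag{$H$}
\nu,\ \frac1\nu,\ \kappa,\ \frac1\kappa\ \text{ are bounded on }[1,\infty),\qquad \lim_{y\to\infty}\ \osc_{[y,2y]}\nu=0 .
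\end{equation}

\begin{teo}\label{main}
Assume \eqref{data} and \eqref{H}. Let $[0,T_*)$ be the maximal interval of existence of the unique strong solution of \eqref{NSF} with initial value $(u_0,\the\numexpr0\relax\theta_0)$.
\begin{itemize}
\item[(i)] If $n=2$, then $T_*=\infty$.
\item[(ii)] If $\chi=0$, then $T_*=\infty$ for every $n\ge2$.
\item[(iii)] In general, if $T_*<\infty$, then $u\notin L^p(\Omega_{T_*})$ for every $p>n+2$.
\end{itemize}
\end{teo}

\begin{rmk}
The first half of \eqref{H} is the usual assumption in the theory of weak solutions. The second half holds if $\nu$ has a limit at infinity, for instance if it is monotone, and also if $y\nu'(y)\to0$. Nothing limits $\nu'$ on a bounded range of temperatures, nor the ratio $\sup\nu/\inf\nu$. Thus the Arrhenius law $\nu(\theta)=\nu_\infty e^{E/\theta}$ is covered for every activation energy $E$ and every initial temperature.
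\end{rmk}

\begin{rmk}
The proof also applies on the torus, for $u_0$ and $f$ of zero mean. It does not cover a prescribed wall temperature. For laws that violate \eqref{H} we obtain only proposition \ref{crit} below.
\end{rmk}

We follow the scheme by which Nornberg \cite{N}, using an idea of Wang \cite{W}, extended Caffarelli's iteration \cite{C} to equations with quadratic gradient growth. A rough estimate, which needs no smallness, shows that the critical nonlinearity becomes a perturbation after rescaling. The iteration then runs under an integral smallness condition on the oscillation of the coefficients. In \cite{N} the rough estimate is a Hölder bound. No such bound is available here, and we use instead the sign of the heat source. The temperature is a supersolution, so the weak Harnack inequality makes $\nu(\theta)$ nearly constant in mean at \emph{most} scales around \emph{every} point. We show that the iteration survives the remaining scales. The behavior of subcaloric functions at a point has been exploited in a related way by Herrero, Lacey and Velázquez \cite{HLV} in combustion, and recently by Shi, Wang and Yang \cite{SWY} in chemotaxis.

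A second difficulty is the pressure, since local smoothing for the Stokes system fails at a no-slip wall \cite{K}. We therefore never solve a local Stokes problem. We cut off the forcing term instead, and carry the contribution of the larger scales along the iteration. Tails of this kind appear, in the whole space, in \cite{To2}.

Section \ref{prelim} collects the linear theory. Section \ref{proof} contains the proof of theorem \ref{main}: first the estimates for the linear Stokes system, then the continuity of the temperature, and finally the continuation argument. In section \ref{appl} we derive the following application.

\begin{prop}\label{crit}
Let $\nu,\kappa\in C^2((0,\infty))$ be arbitrary positive functions, assume \eqref{data}, and let $n=2$ or $\chi=0$. If $T_*<\infty$, then $\theta$ is unbounded in $\Omega_{T_*}$.
\end{prop}

\section{Preliminaries}\label{prelim}

Fix $T<\infty$ and $0<\lambda\le\Lambda$. For $z_0=(x_0,t_0)$ with $x_0\in\overline\Omega$ and $t_0\le T$, we write
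\[
U_r=U_r(x_0)=\Omega\cap B_r(x_0),\qquad Q_r=Q_r(z_0)=U_r\times(t_0-r^2,t_0).
\]
There is $r_0=r_0(\Omega)\le1$ such that, for $r\le r_0$, the set $U_r$ is star-shaped with respect to a ball of radius $r/8$. Hence the Poincaré, Sobolev and Gagliardo--Nirenberg inequalities hold in $U_r$ with scale invariant constants. So does Bogovskii's estimate for the equation $\dv\varphi=g$, see \cite[Chapter III]{Ga}.

Let $V=\{w\in H^1_0(\Omega)^n:\dv w=0\}$, with norm $\|\nabla w\|_2$, and recall that $2\|Dw\|_2^2=\|\nabla w\|_2^2$ on $V$. For measurable $a:\Omega_T\to[\lambda,\Lambda]$ and $F\in L^2(\Omega_T)$, we denote by $h=S_aF$ the unique solution in $L^2(0,T;V)\cap H^1(0,T;V')$ of
\[
h_t-\dv(2aDh)+\nabla\pi=\dv F,\qquad h(0)=0 .
\]
For $t<0$ we put $h=0$, $F=0$ and $a=\lambda$. The values of $h$ before a given time depend only on those of $F$ before that time. With $p_*=2(n+2)/n$, the energy estimate reads
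\begin{equation}\label{energy}
\sup_t\|h(t)\|_2+\|\nabla h\|_{L^2(\Omega_T)}+\|h\|_{L^{p_*}(\Omega_T)}\le C(n,\lambda)\,\|F\|_{L^2(\Omega_T)} .
\end{equation}
A bounded vector field on $\Omega$ is the divergence of a bounded matrix field, namely the gradient of its Newtonian potential.

Let $P$ be the Leray projection and $A$ the Stokes operator. In the next statement, (i) is from \cite{FS}. Item (ii) follows from the identity $D(A^{1/8})=H^{1/4}\cap L^2_\sigma$ of \cite{FuM} and the boundedness of $P$ on $H^{1/4}$. Items (iii) and (iv) are standard consequences of \cite{Gi} and \cite{GS}.

\begin{prop}[Stokes estimates]\label{stokes}
Let $1<q<\infty$.
\begin{itemize}
\item[(i)] If $\tau\in\R$, $g_1\in L^q(\Omega)$, $g_2\in W^{1,q}(\Omega)$ and $\int g_2=0$, then the solution of $i\tau w-\Delta w+\nabla\pi=g_1$, $\dv w=g_2$, $w|_{\partial\Omega}=0$ satisfies
\[
|\tau|\|w\|_q+\|\nabla^2w\|_q+\|\nabla\pi\|_q\le C(\Omega,q)\,\{\|g_1\|_q+\|\nabla g_2\|_q+|\tau|\|g_2\|_{-1,q}\},
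\]
where $\|g\|_{-1,q}=\sup\{|\int g\phi|:\phi\in W^{1,q'}(\Omega),\ \|\nabla\phi\|_{q'}\le1\}$.
\item[(ii)] $\|A^{1/8}P\varphi\|_2\le C\|\varphi\|_2^{3/4}\|\varphi\|_{H^1}^{1/4}$ for all $\varphi\in H^1(\Omega)^n$.
\item[(iii)] For $q\le\tilde q\le\infty$, $k\in\{0,1\}$ and $t>0$,
\[
\|\nabla^ke^{-tA}Pw\|_{\tilde q}\le Ct^{-\frac k2-\frac n2(\frac1q-\frac1{\tilde q})}\|w\|_q,\qquad
\|e^{-tA}P\dv F\|_\infty\le Ct^{-\frac12-\frac n{2q}}\|F\|_q .
\]
\item[(iv)] $\|\nabla S_cF\|_{L^q(\Omega_T)}\le C\|F\|_{L^q(\Omega_T)}$, uniformly for constants $c\in[\lambda,\Lambda]$.
\end{itemize}
\end{prop}

For the temperature we use the classical scalar theory of \cite{AS}, \cite{Ar}, \cite{Tr}. Here $\mathcal C_r=B_r(x_0)\times(t_0-r^2,t_0)$.

\begin{prop}[Scalar estimates]\label{scalar}
Let $Lw=w_t-\dv(\mathbf A\nabla w)+b\cdot\nabla w$ in $\R^{n+1}$, where $\mathbf A$ is measurable, bounded and uniformly elliptic, and $b\in L^p$ with $p>n+2$. The following hold for $r\le1$, with constants depending only on $n$, $p$, $\|b\|_p$ and the ellipticity bounds.
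\begin{itemize}
\item[(i)] If $w\ge0$ and $Lw\ge0$ in $\mathcal C_{4r}$, and $0<\eps\le1/4$, then
\[
r^{-n-2}\int_{t_0-r^2}^{t_0-\eps r^2}\!\!\int_{B_{2r}}w\le C_\eps\inf_{B_{2r}\times(t_0-\eps^2r^2,\,t_0)}w .
\]
\item[(ii)] There is $\alpha_0>0$ such that, if $Lw=0$ in $\mathcal C_r$ and $\rho\le r/2$, then
\[
\sup_{\mathcal C_{r/2}}|w|+(r/\rho)^{\alpha_0}\osc_{\mathcal C_\rho}w\le Cr^{-n-2}\int_{\mathcal C_r}|w| .
\]
\item[(iii)] The fundamental solution satisfies $0\le\Gamma(x,t;y,t')\le C(|x-y|+\sqrt{t-t'}\,)^{-n}$ for $0<t-t'\le1$.
\end{itemize}
\end{prop}

\begin{rmk}\label{reflect}
These estimates apply to $\theta$ up to the boundary. Write $\Omega$ locally as $\{x_n>\phi(x')\}$ with $|\nabla\phi|\le1/2$. The map $y=(x',x_n-\phi(x'))$ preserves volume and is $2$-bi-Lipschitz. By the Neumann condition, the even extension of $\theta$ across $\{y_n=0\}$ is a weak solution of an equation $L\theta=g$ as above, where $g$ is the even extension of the heat source. The image of $U_r(x_0)$ lies in $B_{2r}(y_0)$, and the values of the extension in $B_{4r}(y_0)$ are values of $\theta$ in $\overline{U_{8r}(x_0)}$. Outside the cylinder under consideration we set $\mathbf A=I$ and $b=0$.
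\end{rmk}

The last linear result is in \cite[Chapter IV]{LSU} for the scalar problem, and in \cite{So}, \cite{BP} for the Stokes system.

\begin{prop}[Maximal regularity]\label{maxreg}
Let $a\in C(\overline{\Omega_T})$ be positive, $b\in L^\infty(\Omega_T)$ and $g\in L^s(\Omega_T)$. For initial data as in \eqref{data}, the Neumann problem for $w_t-a\Delta w+b\cdot\nabla w=g$ has a unique solution in $W^{2,1}_s(\Omega_T)$, with the corresponding estimate. If $\nabla a\in C(\overline{\Omega_T})$, the same holds for the no-slip problem for $w_t-a\Delta w+\nabla\pi=g$, $\dv w=0$.
\end{prop}

\begin{prop}[Local solutions]\label{local}
Let $\nu,\kappa\in C^2((0,\infty))$ be positive and assume \eqref{data}. Then \eqref{NSF} has a unique maximal strong solution, and $\theta\ge\theta_*:=\min\theta_0$. If $T_*<\infty$, then $(u,\theta)\notin W^{2,1}_s(\Omega_{T_*})$.
\end{prop}

\begin{proof}
This is the usual contraction argument. Apply proposition \ref{maxreg} with the coefficients $\nu(\theta_0)$ and $\kappa(\theta_0)$. Since $W^{2,1}_s\subset C^{1+\alpha,(1+\alpha)/2}$ for some $\alpha>0$, the terms $(\nu(\theta)-\nu(\theta_0))\Delta u$ and $(\kappa(\theta)-\kappa(\theta_0))\Delta\theta$, and all first order terms, have a small Lipschitz constant into $L^s$ on short time intervals. The lower bound is the minimum principle. If $(u,\theta)\in W^{2,1}_s(\Omega_{T_*})$, then its trace at $T_*$ satisfies \eqref{data}, and the solution can be continued.
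\end{proof}

\section{Proof of theorem \ref{main}.}\label{proof}

In the first two subsections, constants may depend on $\Omega,T,\lambda,\Lambda$ and on the exponents involved. They never depend on $z_0$.

\subsection{Constant viscosity}

We first measure the effect of a distant force. Put
\[
\beta_0=\frac n2+\frac3{16}.
\]
All that matters about this number is that it exceeds the critical exponent $n/2$.

\begin{lem}\label{off}
There are $\sigma\in(0,1/2)$, $q_0>2$ and $C$ with the following property. Let $c\in[\lambda,\Lambda]$ be a constant, let $F\in L^2(\Omega_T)$ vanish in $Q_R(z_0)$, and let $h=S_cF$. Then, for all $r>0$,
\begin{equation}\label{off1}
\|\nabla h\|_{L^2(Q_r)}\le C(r/R)^{\beta_0}\|F\|_2,\qquad \|h\|_{L^{p_*}(Q_r)}\le C(r/R)^{n/2}\|F\|_2 .
\end{equation}
Moreover, with $e_0=\frac12-\frac1{q_0}$,
\begin{equation}\label{off2}
\|\nabla h\|_{L^{q_0}(Q_{\sigma R})}\le CR^{-(n+2)e_0}\|F\|_2 .
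\end{equation}
\end{lem}

\begin{proof}
If $R>\operatorname{diam}\Omega+\sqrt T$, then $h=0$ for $t<t_0$. Otherwise we may replace $R$ by $\min\{R,r_0\}$, at the cost of changing $C$ and $\sigma$. So we assume $R\le r_0$, and we set $\sigma=2^{-n-1}$ and $m=16n$. By \eqref{energy}, it suffices to prove \eqref{off1} for $r\le\sigma R$.

We begin with the resolvent problem. Its pressure is estimated through fractional powers of $A$, as in \cite{To1}. The gain of spatial integrability is in the spirit of \cite{Se}.

\begin{claim}\label{res}
Let $\tau\ne0$ and $\mu=|\tau|R^2$. Suppose that $\|\Phi\|_{L^2(\Omega)}\le1$, that $\Phi=0$ in $U_R$, and that $w\in V$ solves $i\tau w-\Delta w+\nabla\pi=\dv\Phi$. Then
\[
\|\nabla w\|_{L^m(U_{\sigma R})}\le CR^{\frac nm-\frac n2}\mu^{-\frac18},\qquad
\|w\|_{L^\infty(U_{\sigma R})}\le CR^{1-\frac n2}\mu^{-\frac18}(1+\mu)^{-\frac{15}{32}} .
\]
\end{claim}

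\begin{proof}
We have $w=A^{1/2}(i\tau+A)^{-1}g$, where $g=A^{-1/2}P\dv\Phi$ and $\|g\|_2\le1$. The spectral theorem gives
\[
\|\nabla w\|_2\le1,\qquad \|w\|_2\le|\tau|^{-1/2},\qquad \|A^{-1/8}w\|_2\le|\tau|^{-5/8}.
\]
Proposition \ref{stokes}(ii) therefore yields
\begin{equation}\label{neg}
|\tau|\,\Big|\int_\Omega w\cdot\varphi\Big|\le C\mu^{3/8}\,\{R^{-1}\|\varphi\|_2+\|\nabla\varphi\|_2\}\qquad\text{for all }\varphi\in H^1(\Omega)^n .
\end{equation}
Note that $\varphi$ need not vanish on $\partial\Omega$.

Normalize $\pi$ to have zero mean in $U_R$. Test the equation with $\varphi\in H^1_0(U_R)^n$ such that $\dv\varphi=\bar\pi$ and $\|\nabla\varphi\|_2\le C\|\pi\|_{L^2(U_R)}$. By \eqref{neg}, $\|\pi\|_{L^2(U_R)}\le C(1+\mu^{3/8})$. The Hölder and Gagliardo--Nirenberg inequalities give
\[
\|w\|_{L^2(U_R)}\le CR^{3/4}\|w\|_2^{1/4}\|\nabla w\|_2^{3/4}\le CR\mu^{-1/8}.
\]
With all norms taken in $L^q(U_\rho)$, define
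\begin{align*}
K(q,\rho)&=R^{\frac n2-\frac nq}\,\{R^{-1}\|w\|+\|\nabla w\|+\|\pi\|\},\\
N(q,\rho)&=K(q,\rho)+R^{\frac n2-\frac nq}\,\{\mu R^{-1}\|w\|+\mu^{1/2}\|\nabla w\|+R\|\nabla^2w\|+R\|\nabla\pi\|\}.
\end{align*}
We have shown that $K(2,R)\le CM$, where $M=\mu^{-1/8}(1+\mu)^{1/2}$.

Let $\sigma R\le\rho\le R$, and let $\eta\in C_c^\infty(B_\rho)$ be a standard cutoff equal to $1$ in $B_{\rho/2}$. The pair $(\eta w,\eta\pi)$ is the weak solution of the problem in proposition \ref{stokes}(i) with
\[
g_1=\pi\nabla\eta-2(\nabla\eta\cdot\nabla)w-w\Delta\eta,\qquad g_2=w\cdot\nabla\eta .
\]
That proposition and the inequality $\|\nabla(\eta w)\|_q^2\le C\|\eta w\|_q\|\nabla^2(\eta w)\|_q$ give
\begin{equation}\label{step}
N(q,\rho/2)\le CK(q,\rho)+CR^{1+\frac n2-\frac nq}\,|\tau|\,\|g_2\|_{-1,q}.
\end{equation}
As $\int g_2=0$, we may compute $\|g_2\|_{-1,q}$ using only functions $\phi$ of zero mean in $U_\rho$.

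For $q=2$ and $\rho=R$, we apply \eqref{neg} to $\varphi=R\phi\nabla\eta$ and use Poincaré's inequality. This gives $R|\tau|\|g_2\|_{-1,2}\le C\mu^{3/8}$, so $N(2,R/2)\le CM$.

Now let $2\le q\le\tilde q\le m$ with $\frac1q-\frac1{\tilde q}\le\frac1{2n}$. Sobolev's inequality in $U_\rho$, applied to $w,\nabla w,\pi$ and to $\phi$, gives
\[
K(\tilde q,\rho)\le CN(q,\rho),\qquad \|g_2\|_{-1,\tilde q}\le CR^{\frac n{\tilde q}-\frac nq}\|w\|_{L^q(U_\rho)} .
\]
By \eqref{step}, $N(\tilde q,\rho/2)\le CN(q,\rho)$. After $n$ such steps we reach $N(m,\sigma R)\le CM$, which contains the first estimate of the claim. The second follows from
$\|w\|_\infty\le C\|w\|_m^{15/16}(\|\nabla w\|_m+R^{-1}\|w\|_m)^{1/16}$ in $U_{\sigma R}$.
\end{proof}

We return to the lemma. We may assume that $\|F\|_2=1$ and that $F=0$ for $t>t_0$. By linearity there are two cases.

Suppose first that $F=0$ for $t>t_1:=t_0-R^2$. Then $h(t)=e^{-c(t-t_1)A}h(t_1)$ for $t>t_1$, and $\|h(t_1)\|_2\le C$. For $t>t_0-\sigma^2R^2$, proposition \ref{stokes}(iii) gives $\|h(t)\|_\infty+R\|\nabla h(t)\|_\infty\le CR^{-n/2}$. This implies \eqref{off1} and \eqref{off2}.

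Suppose next that $F=0$ in $U_R\times\R$. We continue $h$ as a solution for all times, so that $h\in L^2(\R;V)$, and take the Fourier transform in $t$. Claim \ref{res} applies to $\hat h(\tau)$, with frequency $\tau/c$ and force $\hat F(\tau)/c$. Since $\mu^{-1/4}(1+\mu)^{-15/16}$ is integrable, the Cauchy--Schwarz inequality in $\tau$ gives $|h|\le CR^{-n/2}$ in $U_{\sigma R}\times\R$. This proves the second estimate in \eqref{off1}.

Write $h=\sum_{j\ge0}h_j$, where $h_0$ contains the frequencies $|\tau|R^2\le1$, and $h_j$ contains those with $2^{j-1}<|\tau|R^2\le2^j$. By the claim and Cauchy--Schwarz,
\begin{equation}\label{dy1}
\sup_t\|\nabla h_j(t)\|_{L^m(U_{\sigma R})}\le CR^{\frac nm-\frac n2-1}\,2^{3j/8}\qquad(j\ge0).
\end{equation}
By the claim, Hölder's inequality in $x$ and Plancherel's theorem,
\begin{equation}\label{dy2}
\|\nabla h_j\|_{L^2(U_r\times\R)}\le C(r/R)^{\frac n2-\frac1{16}}\,2^{-j/8}\qquad(j\ge1).
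\end{equation}
Consequently
\[
\|\nabla h\|_{L^2(Q_r)}\le C\Big(\frac rR\Big)^{\frac n2-\frac1{16}}\sum_{j\ge0}\min\Big\{\frac rR\,2^{3j/8},\,2^{-j/8}\Big\}\le C\Big(\frac rR\Big)^{\frac n2-\frac1{16}+\frac14},
\]
which is the first estimate in \eqref{off1}. Finally let $\frac1{q_0}=\frac78\cdot\frac12+\frac18\cdot\frac1m$. Interpolation between \eqref{dy2} and \eqref{dy1} gives $\|\nabla h_j\|_{L^{q_0}(Q_{\sigma R})}\le CR^{-(n+2)e_0}2^{-j/16}$ for $j\ge1$. For $j=0$ this bound follows from \eqref{dy1} alone. Summing in $j$ proves \eqref{off2}.
\end{proof}

\subsection{Approximation and iteration}

Fix $z_0$ and a measurable $a:\Omega_T\to[\lambda,\Lambda]$. The mean oscillation of $a$ and the Morrey norms at $z_0$ are
\[
\omega_a(r)=\min_{c\in[\lambda,\Lambda]}\ r^{-n-2}\int_{Q_r}|a-c|,\qquad [w]_{q,\beta}=\sup_{r>0}\ r^{-\beta}\|w\|_{L^q(Q_r)} .
\]
Since $\Omega_T$ is bounded, $[w]_{q,\beta'}\le C[w]_{q,\beta}$ for $0\le\beta'\le\beta$.

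Let $0<\beta<\beta_1<\beta_0$, and let $v=S_aG$ with $[G]_{2,\beta}\le1$. The quantity we iterate is
\[
\Psi(r)=\sup_{R\ge r}\ (r/R)^{\beta_1}\|\nabla v\|_{L^2(Q_R)} ,
\]
which is nondecreasing in $r$. The following approximation lemma needs smallness at one scale only.

\begin{lem}\label{approx}
There is $C_0\ge1$ such that, for every $\eps\in(0,1)$, there exists $\delta>0$ for which $\omega_a(r)\le\delta$ implies
\[
\|\nabla v\|_{L^2(Q_\rho)}\le C_0\,\{(\rho/r)^{\beta_0}+\eps\}\,\Psi(r)+C_0r^\beta\qquad\text{for all }\rho\le r .
\]
Neither $C_0$ nor $\delta$ depends on $a$, $G$ or $r$.
\end{lem}

\begin{proof}
We consider only times $t<t_0$. Let $c$ realize $\omega_a(r)$, and put $E=\Psi(r)+r^\beta$ and $F=G+2(a-c)Dv$. Then $v=S_cF$, and
\begin{equation}\label{Fj}
\|F\|_{L^2(Q_{2^{j+1}r})}\le C\,2^{j\beta_1}E\qquad(j\ge0).
\end{equation}
Let $k$ be a large integer and $d=r/(2k)$. By the pigeonhole principle there is $r'\in[r/2,r-d]$ such that $Q'=Q_{r'}$ and $Q''=Q_{r'+d}$ satisfy
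\[
\|\nabla v\|_{L^2(Q''\setminus Q')}\le k^{-1/2}E .
\]

Set $h=S_c(F-F\one_{Q''})$ and $w=v-h=S_c(F\one_{Q''})$. In $Q'$ we write $Dv=Dh+Dw$, and we move the term containing $Dw$ to the left hand side. With $\tilde a=c+(a-c)\one_{Q'}$, this gives
\[
w=S_{\tilde a}\big(G\one_{Q''}+2(a-c)\one_{Q''\setminus Q'}Dv+2(a-c)\one_{Q'}Dh\big).
\]
Since $\lambda\le\tilde a\le\Lambda$, estimate \eqref{energy} yields
\begin{equation}\label{west}
\|\nabla w\|_2\le C\,\{r^\beta+k^{-1/2}E+\|(a-c)\nabla h\|_{L^2(Q')}\}.
\end{equation}

Decompose $h=\sum_{j\ge0}h^j$, where $h^0=S_c(F\one_{Q_{2r}\setminus Q''})$ and $h^j=S_c(F\one_{Q_{2^{j+1}r}\setminus Q_{2^jr}})$ for $j\ge1$. The force in $h^j$ vanishes in $Q_{2^{j-1}r}$. So \eqref{off1} and \eqref{Fj} give, with $C$ independent of $k$,
\begin{equation}\label{hj}
\|\nabla h^j\|_{L^2(Q_\rho)}\le C(\rho/r)^{\beta_0}\,2^{-j(\beta_0-\beta_1)}E .
\end{equation}
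In particular $\|\nabla h\|_{L^2(Q_\rho)}\le C(\rho/r)^{\beta_0}E$.

It remains to bound the last term in \eqref{west}. Let $J$ be a large integer and $h'=\sum_{j\le J}h^j$. Cover $Q'$ by $C(k)$ cylinders $Q_{\sigma d}(z_i)$ with $z_i\in\overline{Q'}$. Each $Q_d(z_i)$ lies in $Q''$, so \eqref{off2} and \eqref{Fj} give $\|\nabla h'\|_{L^{q_0}(Q')}\le C(k,J)\,r^{-(n+2)e_0}E$. We use Hölder's inequality for $h'$, and \eqref{hj} with $\rho=r$ for $j>J$. The result is
\[
\|(a-c)\nabla h\|_{L^2(Q')}\le\{C(k,J)\,\delta^{e_0}+C\,2^{-J(\beta_0-\beta_1)}\}\,E .
\]
Choosing first $k$ and $J$, and then $\delta$, we obtain $\|\nabla w\|_2\le Cr^\beta+\eps E$. Since $v=h+w$, the lemma follows.
\end{proof}

In \cite{C}, \cite{N} the coefficients have small oscillation at all small scales. We only ask that the exceptional scales have density zero: for all $\delta,\eta>0$ there is $N(\delta,\eta)$ such that
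\begin{equation}\label{G}\tag{$G$}
\#\{0\le k<K:\ \omega_a(2^{-k})>\delta\}\le\eta K+N(\delta,\eta)\qquad\text{for all }K\ge1 .
\end{equation}

\begin{prop}\label{morrey}
Assume \eqref{G} at $z_0$. Let $0<\beta'<\beta<\beta_0$ and $v=S_aG$. Then
\[
[\nabla v]_{2,\beta'}\le C[G]_{2,\beta}.
\]
If $\beta'<n/2$, then also $[v]_{p_*,\beta'}\le C[G]_{2,\beta}$. The constant depends on $a$ only through $\lambda$, $\Lambda$ and the function $N$.
\end{prop}

\begin{proof}
Normalize $[G]_{2,\beta}=1$ and fix $\beta_1\in(\beta,\beta_0)$. Choose $\gamma=2^{-l}$ with $4C_0\gamma^{\beta_1}\le\gamma^\beta$, and let $\delta$ be given by lemma \ref{approx} for $\eps=\gamma^{\beta_1}$.

Suppose that $\omega_a(r)\le\delta$. In the supremum defining $\Psi(\gamma r)$, the radii $R\ge r$ contribute $\gamma^{\beta_1}\Psi(r)$, and the radii $R\in[\gamma r,r]$ are controlled by the lemma. Hence
\[
\Psi(\gamma r)\le2C_0\gamma^{\beta_1}\Psi(r)+C_0r^\beta\le\tfrac12\gamma^\beta\Psi(r)+C_0r^\beta .
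\]
Put $Y_k=\max\{\gamma^{-k\beta}\Psi(\gamma^k),\,2C_0\gamma^{-\beta}\}$. We have shown that $Y_{k+1}\le Y_k$ when $\omega_a(\gamma^k)\le\delta$. For the other indices $Y_{k+1}\le\gamma^{-\beta}Y_k$, because $\Psi$ is nondecreasing. Also $Y_0\le C$, by \eqref{energy}. Thus \eqref{G} gives
\[
\Psi(\gamma^K)\le C\gamma^{\beta K}\gamma^{-\beta(\eta lK+N(\delta,\eta))}.
\]
Taking $\eta=(\beta-\beta')/(\beta l)$ proves the first estimate.

For the second, write $v=S_\lambda F$ with $F=G+2(a-\lambda)Dv$, so that $[F]_{2,\beta'}\le C$. Split $F$ into its restrictions to $Q_r$ and to the sets $Q_{2^{j+1}r}\setminus Q_{2^jr}$, $j\ge0$. By \eqref{energy} and \eqref{off1},
\[
\|v\|_{L^{p_*}(Q_r)}\le Cr^{\beta'}+C\sum_{j\ge0}2^{-jn/2}(2^jr)^{\beta'}\le Cr^{\beta'}.\qedhere
\]
\end{proof}

Once the viscosity is known to be continuous, we will need the following $L^q$ estimate. It is obtained by freezing the coefficient.

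\begin{lem}\label{Lq}
Let $a\in C(\overline{\Omega_T})$ and $2\le q<\infty$. There are $\ell_0,C>0$, depending also on $a$, with the following property. Let $I=(t_1,t_2)\subset(0,T)$ have length at most $\ell_0$, let $G=0$ for $t<t_1$, and let $v=S_aG$ satisfy $\nabla v\in L^q(\Omega\times I)$. Then $\|\nabla v\|_{L^q(\Omega\times I)}\le C\|G\|_{L^q(\Omega\times I)}$.
\end{lem}

\begin{proof}
Let $R$ be small and $\ell_0\le\sigma^2R^2$. Cover $\Omega$ by sets $U_{\sigma R}(x_i)$ such that the overlap of the $U_R(x_i)$ is bounded independently of $R$. Put $c_i=a(x_i,t_1)$ and consider the operator
\[
F\longmapsto\one_{U_{\sigma R}(x_i)\times I}\,\nabla S_{c_i}\big(F\one_{(\Omega\setminus U_R(x_i))\times I}\big).
\]
Its norm on $L^2$ is at most $C(\ell_0/R^2)^{e_0}$, by \eqref{off2} at $(x_i,t_2)$ and Hölder's inequality. Its norm on $L^{2q}$ is at most $C$, by proposition \ref{stokes}(iv). By interpolation, its norm on $L^q$ is at most $C(\ell_0/R^2)^{e_1}$ for some $e_1>0$.

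Since $v=S_{c_i}(G+2(a-c_i)Dv)$, we obtain, with all time integrals over $I$,
\[
\|\nabla v\|_{L^q(U_{\sigma R}(x_i)\times I)}\le C\|G\|_q+C\varpi(R)\|\nabla v\|_{L^q(U_R(x_i)\times I)}+C(\ell_0/R^2)^{e_1}\|\nabla v\|_q ,
\]
where $\varpi$ is a modulus of continuity of $a$. Sum the $q$-th powers over $i$. The last two terms are absorbed if we choose first $R$ and then $\ell_0$ small.
\end{proof}

\subsection{Continuity of the temperature}

From now on $(u,\theta)$ is the maximal strong solution, and we suppose that $T:=T_*<\infty$. By \eqref{H} there are $\lambda,\Lambda>0$ with $\lambda\le\nu,\kappa\le\Lambda$ on $[\theta_*,\infty)$. We set $a=\nu(\theta)$. Testing the momentum equation with $u$ and integrating the heat equation, we get
\begin{equation}\label{basic}
\sup_{t<T}\,\{\|u(t)\|_2+\|\theta(t)\|_1\}+\|\nabla u\|_{L^2(\Omega_T)}+\|u\|_{L^{p_*}(\Omega_T)}<\infty .
\end{equation}
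In this subsection and the next we also assume that
\begin{equation}\label{sub}
\chi u\in L^p(\Omega_T)\quad\text{for some }p\in(n+2,\infty),
\end{equation}
which is trivially true when $\chi=0$. Constants may now depend on the solution, but still not on $z_0$.

\begin{lem}\label{good}
Condition \eqref{G} holds at every $z_0\in\overline\Omega\times[T/2,T)$, with $N(\delta,\eta)$ independent of $z_0$.
\end{lem}

\begin{proof}
We discard the indices $k<k_0$, where $k_0=k_0(\Omega,T)$ is so large that the remaining cylinders lie in $\{t>0\}$ and remark \ref{reflect} applies to them. Let $m_k=\inf_{Q_{2^{-k}}}\theta$. This sequence is nondecreasing, and \eqref{basic} gives
\begin{equation}\label{mk}
\theta_*\le m_k\le C\,2^{nk}.
\end{equation}

Let $\eps=2^{-l}\le1/4$, $r=2^{-k}$ and $d_k=m_{k+l}-m_{k-3}$. The function $\theta-m_{k-3}$ is a nonnegative supersolution in $Q_{8r}$. By proposition \ref{scalar}(i),
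\[
\int_{Q_r\cap\{t<t_0-\eps r^2\}}(\theta-m_{k-3})\le C_\eps\,d_k\,r^{n+2}.
\]
Put $B=C_\eps/\eps$. By Chebyshev's inequality, $\theta$ takes its values in $I_k=[m_{k-3},\,m_{k-3}+Bd_k]$ on $Q_r$, except on a set of measure at most $C(n)\eps r^{n+2}$. Hence
\[
\osc_{I_k}\nu\le\eps\quad\Longrightarrow\quad\omega_a(2^{-k})\le C(n,\Lambda)\,\eps .
\]
Fix $l$ so that $C(n,\Lambda)\eps\le\delta$. It remains to count the indices $k<K$ with $\osc_{I_k}\nu>\eps$.

Let $\Gamma_0>1$. By \eqref{H} there is $M>\theta_*$ such that $\osc_{[y,(1+B\Gamma_0)y]}\nu\le\eps$ for all $y\ge M$. By uniform continuity there is $d\in(0,1)$ such that $\osc_{[y,y+Bd]}\nu\le\eps$ for all $y\in[\theta_*,M]$. So each index to be counted satisfies one of the conditions
\[
\text{(a)}\quad m_{k+l}>\Gamma_0\,m_{k-3},\qquad\qquad\text{(b)}\quad m_{k-3}<M\ \text{ and }\ d_k>d .
\]
By telescoping and \eqref{mk},
\[
\sum_{k_0\le k<K}\log\frac{m_{k+l}}{m_{k-3}}\le(l+3)\log\frac{m_{K+l}}{\theta_*}\le C_lK .
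\]
Thus (a) occurs at most $C_lK/\log\Gamma_0$ times, which is at most $\eta K$ if $\Gamma_0$ is large. In case (b), the bounded nondecreasing sequence $\min\{m_j,M+1\}$ grows by at least $d$ between $j=k-3$ and $j=k+l$. This occurs at most $(l+3)(M+1)/d$ times.
\end{proof}

\begin{lem}\label{holder}
The temperature is bounded and uniformly Hölder continuous in $\Omega_T$.
\end{lem}

\begin{proof}
We first show that the heat source is subcritical.

\begin{claim}\label{source}
There is $\alpha>0$ such that $\int_{Q_r(z_0)\cap\Omega_T}|\nabla u|^2\le Cr^{n+\alpha}$ for all $r>0$ and all $z_0\in\overline\Omega\times(0,T)$.
\end{claim}

\begin{proof}
Let $\zeta(t)$ be smooth, with $\zeta=0$ for $t\le T/2$ and $\zeta=1$ for $t\ge3T/4$. Both $u$ and $\nabla u$ are bounded for $t\le3T/4$. So it suffices to estimate $v=\zeta u$, at points with $t_0\ge T/2$. We have
\begin{equation}\label{cut}
v=S_aG,\qquad G=G_0-\chi\,u\otimes v,\qquad \dv G_0=\zeta'u+\zeta f,
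\end{equation}
with $G_0$ bounded. Let $e=\min\{1-\frac{n+2}p,\frac3{16}\}$. By \eqref{sub}, $\|\chi u\|_{L^{n+2}(Q_r\cap\Omega_T)}\le Cr^e$.

Suppose that $[v]_{p_*,\beta}\le C$ for some $\beta\in[0,n/2)$. For $\beta=0$ this is \eqref{basic}. Since $\frac1{n+2}+\frac1{p_*}=\frac12$, we get $[G]_{2,\beta+e}\le C$, and $\beta+e<\beta_0$. Lemma \ref{good} and proposition \ref{morrey} give $[\nabla v]_{2,\beta+e/2}\le C$. If $\beta+e/2>n/2$, the claim is proved. Otherwise the same proposition gives $[v]_{p_*,\beta+e/4}\le C$, and we repeat the argument with $\beta+e/4<n/2$ in place of $\beta$. The process stops after finitely many steps.
\end{proof}

We work in the coordinates of remark \ref{reflect}, or in the original ones away from the boundary. There $L\theta=g\ge0$, and claim \ref{source} gives $\int_{\mathcal C_\rho(z)}g\le C\rho^{n+\alpha}$ for all small cylinders. Let $T/2\le t_0<T$ and $r\le r_1$, where $r_1$ is small and fixed. Define
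\[
W_r(z)=\int_{\mathcal C_r(z_0)}\Gamma(z;z')\,g(z')\,dz' .
\]
For $z\in\mathcal C_r(z_0)$, proposition \ref{scalar}(iii) and a dyadic decomposition around $z$ give
\[
0\le W_r(z)\le C\sum_{j\ge-1}(2^{-j}r)^{-n}(2^{-j}r)^{n+\alpha}\le Cr^\alpha .
\]
Moreover $L(\theta-W_r)=0$ in $\mathcal C_r(z_0)$. Proposition \ref{scalar}(ii) with $r=r_1$, together with \eqref{basic}, gives $\theta(z_0)\le C$. So $\theta$ is bounded in $\Omega_T$. A second application gives
\[
\osc_{\mathcal C_\rho(z_0)}\theta\le C(\rho/r)^{\alpha_0}+Cr^\alpha\qquad\text{for }2\rho\le r\le r_1 ,
\]
and the choice $r=\sqrt\rho$ finishes the proof.
\end{proof}

\subsection{Continuation}\label{cont}

\begin{proof}[Proof of parts (ii) and (iii) of theorem \ref{main}]
We must show that \eqref{sub} is incompatible with $T=T_*<\infty$. By lemma \ref{holder}, both $a$ and $\kappa(\theta)$ extend continuously to $\overline{\Omega_T}$.

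For small $\ell$, take a cutoff $\zeta$ that vanishes for $t\le T-\ell$ and equals $1$ for $t\ge T-\ell/2$. Then $v=\zeta u$ satisfies \eqref{cut}, where $|G_0|\le C_\ell$ and $G=0$ for $t<T-\ell$. Let $I=(T-\ell,t_2)$ with $t_2<T$, so that $v$ and $\nabla v$ are bounded on $\Omega\times I$. We apply Duhamel's formula to $v=S_\lambda(G+2(a-\lambda)Dv)$, and use proposition \ref{stokes}(iii) and lemma \ref{Lq}. With norms over $\Omega\times I$ and $e_2=\frac12-\frac{n+2}{2p}>0$, we find
\[
\|v\|_\infty\le C\ell^{e_2}\{\|G\|_p+\|\nabla v\|_p\}\le C\ell^{e_2}\|G\|_p\le C_\ell+C\ell^{e_2}\|\chi u\|_{L^p(\Omega_T)}\|v\|_\infty .
\]
Here $C$ is independent of $\ell$ and $t_2$. For small $\ell$ the last term is absorbed, and letting $t_2\to T$ we obtain $u\in L^\infty(\Omega_T)$. Thus $G$ is bounded. Lemma \ref{Lq} with $q=2s$, and a smaller $\ell$ if necessary, now gives $\nabla u\in L^{2s}(\Omega_T)$.

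The function $\Theta=\int_1^\theta\kappa(y)\,dy$ satisfies the Neumann condition and
\[
\Theta_t-\kappa(\theta)\Delta\Theta+\chi\,u\cdot\nabla\Theta=2\kappa(\theta)\nu(\theta)|Du|^2\in L^s(\Omega_T).
\]
By proposition \ref{maxreg}, $\Theta\in W^{2,1}_s(\Omega_T)$. Hence $\theta\in W^{2,1}_s(\Omega_T)$ and $\nabla a\in C(\overline{\Omega_T})$. Finally
\[
u_t-a\Delta u+\nabla\pi=f+2(Du)\nabla a-\chi\,(u\cdot\nabla)u\in L^s(\Omega_T),
\]
so $u\in W^{2,1}_s(\Omega_T)$ by the same proposition. This contradicts proposition \ref{local}.
\end{proof}

\subsection{The planar case}

For $n=2$ the energy estimate gives $u\in L^4(\Omega_T)$, which just misses \eqref{sub}. The missing gain comes from a reverse Hölder inequality in time. Such self-improvement is known for linear parabolic systems, see \cite{ABES}.

\begin{proof}[Proof of part (i) of theorem \ref{main}]
Let $n=2$ and suppose that $T=T_*<\infty$. By subsection \ref{cont}, it is enough to verify \eqref{sub}. Put $g(t)=1+\|\nabla u(t)\|_2$. Ladyzhenskaya's inequality and \eqref{basic} give $\|u\otimes u\|_2\le C\|u\|_2\|\nabla u\|_2\le Cg$. The momentum equation then gives $\|u_t\|_{V'}\le Cg$.

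Let $J=(b-2\ell,b)\subset(0,T)$, and let $\bar g\ge1$ and $\bar u\in V$ be the time averages of $g$ and $u$ over $J$. Then $\|\bar u\|_V\le\bar g$. On $J$, the function $w=u-\bar u$ satisfies $\|w\|_{V'}\le C\ell\bar g$, and so
\[
\|w\|_2^2\le\|w\|_{V'}\|w\|_V\le C\ell\,\bar g\,(g+\bar g).
\]
Hence there is $t_1\in(b-2\ell,b-\ell)$ with $\|w(t_1)\|_2^2\le C\ell\bar g^2$. We test the momentum equation with $w$. Since $\int u\otimes u:\nabla u=0$, we obtain
\[
\frac12\frac d{dt}\|w\|_2^2+\lambda\|\nabla u\|_2^2\le\int_\Omega(2aDu-\chi\,u\otimes u):\nabla\bar u+\int_\Omega f\cdot w\le Cg\bar g .
\]
Integration from $t_1$ to $b$ gives
\begin{equation}\label{rh}
\int_{b-\ell}^bg^2\,dt\le C\ell\,\bar g^2 .
\end{equation}

Extend $g$ by zero for $t\ge T$. Let $I$ be an interval that meets $(0,T)$ and whose concentric dilate $5I$ lies in $(0,\infty)$. Apply \eqref{rh} with $\ell=|I|$ and $b=\min\{\sup I,T\}$. Since $J\subset5I$,
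\[
\Big(\frac1{|I|}\int_Ig^2\Big)^{1/2}\le\frac C{|5I|}\int_{5I}g .
\]
By Gehring's lemma \cite[Chapter V]{Gia}, this implies $g\in L^q_{\rm loc}(0,\infty)$ for some $q>2$. As $g$ is bounded near $0$, we have $g\in L^q(0,T)$. The planar Gagliardo--Nirenberg inequality $\|u\|_{q+2}^{q+2}\le C\|u\|_2^2\|\nabla u\|_2^q$ now gives \eqref{sub} with $p=q+2>4$.
\end{proof}

\section{Arbitrary material laws}\label{appl}

Hypothesis \eqref{H} restricts $\nu$ and $\kappa$ only at infinity. Theorem \ref{main} therefore gives information on every other positive law, such as $\nu(\theta)=\theta^\alpha$ or $\nu(\theta)=e^{-\theta}$.

\begin{proof}[Proof of proposition \ref{crit}]
Suppose that $T_*<\infty$ and that $\theta\le M$ in $\Omega_{T_*}$. Choose positive $C^2$ functions $\tilde\nu,\tilde\kappa$ that agree with $\nu,\kappa$ on $(0,M+1]$ and are constant on $[M+2,\infty)$. They satisfy \eqref{H}, so the modified system has a global strong solution by theorem \ref{main}. By uniqueness, this solution coincides with $(u,\theta)$ on $[0,T_*)$. Thus $(u,\theta)\in W^{2,1}_s(\Omega_{T_*})$, which contradicts proposition \ref{local}.
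\end{proof}

\noindent{\small\emph{Correction.} In the statement of theorem \ref{main}, the initial value should read $(u_0,\theta_0)$.}

\end{document}
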